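# The local Weyl problem for Einstein metrics of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

### Le problème de Weyl local pour les métriques d'Einstein à courbure négative ou nulle

**Abstract.** Let $(M,g)$ be a compact Einstein manifold of dimension $n\ge 3$, with nonpositive sectional curvature and strictly convex boundary. We prove that every infinitesimal Einstein deformation fixing the induced metric of the boundary is trivial. We then prove that every metric close to the induced one is the boundary value of an Einstein metric close to $g$, unique up to diffeomorphisms fixing the boundary. Strict convexity can be replaced by mean convexity and a lower bound on the scalar curvature of the boundary. For $n\geq 4$, the previous result of this kind required an umbilical boundary.

**Résumé.** Soit $(M,g)$ une variété d'Einstein compacte de dimension $n\geq 3$, à courbure sectionnelle négative ou nulle et à bord strictement convexe. Nous démontrons sa rigidité infinitésimale à métrique induite fixée. Nous en déduisons que toute métrique voisine sur le bord est induite par une métrique d'Einstein voisine de $g$, unique aux difféomorphismes fixant le bord près.

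&nbsp;

The Weyl problem asks whether a metric of positive curvature on $S^2$ is induced on the boundary of a unique convex body of $\mathbb R^3$. Its solution, due in the smooth case to Nirenberg [Ni] and Pogorelov, has been extended far into hyperbolic geometry. Labourie [La] and Schlenker [S2] proved existence and uniqueness for compact hyperbolic 3-manifolds with smooth strictly convex boundary. Prosanov [Pr] studied polyhedral boundaries, and Dular and Schlenker [DS] have just proved that convex cores are determined by their boundary metric.

In dimension $n\geq4$, prescribing the boundary metric of a manifold of constant curvature is an overdetermined problem. Schlenker [S1] proposed to use Einstein metrics instead, which turns the Weyl problem into the Dirichlet problem for the Einstein equation. He solved it locally near an Einstein metric of pinched negative curvature whose boundary is convex and *umbilical*, and obtained a weaker result in the Ricci-flat case. Umbilicity is very restrictive: among compact domains of $\mathbb H^n$ with convex boundary, it allows only round balls.

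The general convex case presents two difficulties. First, the Dirichlet condition is not elliptic. This was shown by Anderson [An], who introduced elliptic substitutes, such as prescribing the conformal class and the mean curvature; see [AH] and [Jo] for recent work on Einstein manifolds with boundary. Witten [Wi] observed that the linearized Dirichlet problem behaves better when the extrinsic curvature satisfies a definiteness condition, and An and Anderson [AA] used such a condition in Lorentzian signature. Second, even then the linearized problem can have a kernel, as York's black hole in a cavity shows [Yo]. To our knowledge, [S1] is still the best local existence and uniqueness theorem for the Riemannian Dirichlet problem with $n\ge 4$.

We remove both the umbilicity and the pinching hypotheses. The idea comes from Montcouquiol's proof [Mo] that hyperbolic cone-manifolds with angles less than $2\pi$ are infinitesimally rigid among Einstein cone-manifolds, a proof which builds on Koiso [Ko] and Hodgson–Kerckhoff [HK]. He puts the deformation in Bianchi gauge, choosing the behaviour of the gauge field at the singular locus so that the trace vanishes. He then integrates Koiso's Weitzenböck formula, and the angle condition disposes of the boundary term.

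A convex boundary resembles a cone angle less than $2\pi$, since in both cases the curvature concentrated there (after doubling, for a boundary) is positive. Here the boundary term does not vanish. In the right gauge, however, the Gauss equation turns it into a sum of two terms of the right sign. For other Bochner arguments with boundary, concerning deformations of constant curvature, see [HK2] and [KS].

## 1. Presentation of the results

Throughout, $M$ is a compact connected manifold of dimension $n\ge3$ with nonempty boundary $\Sigma$. "Einstein" means $\operatorname{Ric}_g=\lambda g$, for a fixed constant $\lambda\le0$. We write $K$ for the sectional curvature, $\gamma=g^\top$ for the induced metric and $S_\gamma$ for its scalar curvature. The second fundamental form $A$ is taken positive on convex boundaries, and we put
$$H=\operatorname{tr}A,\qquad T=H\gamma-A .$$

The two main results are the following.

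**Theorem (5.2).** *Let $g$ be a smooth Einstein metric on $M$ with $K\le0$ and $T>0$. Every infinitesimal Einstein deformation which does not change $\gamma$ is the Lie derivative of $g$ along a vector field vanishing on $\Sigma$.*

**Theorem (5.5, 6.1).** *Under the same hypotheses, every smooth metric on $\Sigma$ close enough to $\gamma$ is induced by a smooth Einstein metric close to $g$. Among Einstein metrics close to $g$, this metric is unique up to diffeomorphisms fixing $\Sigma$ pointwise.*

The condition $T>0$ holds if $\Sigma$ is strictly convex. It also holds if $H>0$ and $S_\gamma>(n-2)\lambda$, which for $n=3$ is the classical curvature condition of the Weyl problem. No assumption is made on the topology of $M$. The theorems apply, for instance, to every strictly convex domain of $\mathbb R^n$ or of a symmetric space of noncompact type with its Einstein metric, and to every compact hyperbolic manifold with strictly convex boundary. Both are local statements: we do not prove global existence or uniqueness.

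Sections 2 and 3 set up the formulas and the linear theory. In Section 4 we normalize a deformation while letting the boundary slide along its normal by an amount $f$. The normalized deformation $h$ is then trace-free and divergence-free, and Section 5.1 proves the identity
$$\int_M\Big(|d^\nabla h|^2-\sum_{a<b}K_{ab}(h_a+h_b)^2\Big)+\int_\Sigma\Big(T(\xi,\xi)-4f^2\langle T,R_\nu\rangle\Big)=0 .$$
Here the $h_a$ are the eigenvalues of $h$, $\xi$ is a 1-form on $\Sigma$, and $R_\nu$ records the curvatures of the planes normal to $\Sigma$. Under our hypotheses all four terms are nonnegative.

Section 5.2 deals with the lack of ellipticity. We construct an elliptic boundary problem whose solutions near $g$ are exactly those of the Dirichlet problem, so that the ordinary implicit function theorem applies. Section 6 treats regularity and symmetries, and discusses the hypotheses.

## 2. Preliminaries

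### 2.1. Einstein manifolds with boundary

Let $\nu$ be the outward unit normal, so that $A(u,v)=g(\nabla_u\nu,v)$. Let $D$ be the connection of $\gamma$ and $\operatorname{div}=\operatorname{tr}D$. Laplacians are nonnegative. We identify vectors with covectors and symmetric tensors with endomorphisms. The indices $i,j,l$ refer to an orthonormal frame of $\Sigma$.

Define a symmetric tensor $R_\nu$ on $\Sigma$ by $R_\nu(u,u)=K(u,\nu)|u|^2$. If $g$ is Einstein, then $\operatorname{tr}R_\nu=\lambda$, and the Gauss and Codazzi equations give
$$\operatorname{Ric}_\gamma=\lambda\gamma-R_\nu+TA,\qquad \operatorname{div}T=0, \tag{2.1}$$
$$S_\gamma=Q(g),\qquad\text{where}\quad Q(g):=(n-2)\lambda+H^2-|A|^2. \tag{2.2}$$
Note that $\operatorname{tr}T=(n-2)H$, so $T>0$ implies $H>0$.

**Lemma 2.1.** *Let $g$ be Einstein. If $A>0$, or if $H>0$ and $S_\gamma>(n-2)\lambda$, then $T>0$.*

*Proof.* The eigenvalues of $T$ are $H-\kappa_i$, where the $\kappa_i$ are the principal curvatures. The first case is clear. In the second, (2.2) gives $|\kappa_i|\le|A|<H$. ∎

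### 2.2. Deformations of the boundary

Let $g$ be Einstein and let $h$ be a symmetric 2-tensor on $M$. Along $\Sigma$ we put $\sigma=h^\top$ and $w=h(\nu,\cdot)^\top$. From $\nabla_ie_j=D_ie_j-A_{ij}\nu$ and $\nabla_i\nu=Ae_i$ we get
$$\begin{aligned}
\nabla_lh_{ij}&=D_l\sigma_{ij}+A_{li}w_j+A_{lj}w_i,\\
\nabla_ih_{\nu j}&=D_iw_j-(A\sigma)_{ij}+h_{\nu\nu}A_{ij},\\
\nabla_ih_{\nu\nu}&=D_i(h_{\nu\nu})-2(Aw)_i .
\end{aligned}\tag{2.3}$$

We view $h$ as a 1-form with values in $T^*M$, with exterior derivative
$$d^\nabla h(u,v)=(\nabla_uh)(v,\cdot)-(\nabla_vh)(u,\cdot).$$
The components of $d^\nabla h(\nu,\cdot)$ will be written
$$B_{ij}=\nabla_\nu h_{ij}-\nabla_ih_{\nu j},\qquad b_i=\nabla_\nu h_{i\nu}-\nabla_ih_{\nu\nu}.$$
A prime denotes the variation in the direction $h$.

**Lemma 2.2.** $\;Q'(h)=\langle T,B\rangle-\operatorname{div}(Tw)-\langle TA,\sigma\rangle.$

*Proof.* Varying the Christoffel symbols and the length of the conormal gives
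$$2A'_{ij}=\nabla_\nu h_{ij}-\nabla_ih_{\nu j}-\nabla_jh_{\nu i}+h_{\nu\nu}A_{ij}.$$
By (2.3), this is the symmetric part of $B-Dw+A\sigma$. Next,
$$H'=\operatorname{tr}A'-\langle A,\sigma\rangle,\qquad (|A|^2)'=2\langle A,A'\rangle-2\langle A^2,\sigma\rangle,$$
so $Q'=2\langle T,A'\rangle-2\langle TA,\sigma\rangle$. We conclude using $\langle T,A\sigma\rangle=\langle TA,\sigma\rangle$ and $\operatorname{div}T=0$. ∎

We also recall the variation of scalar curvature [Be, 1.174]:
$$S'(\sigma)=\operatorname{div}(\operatorname{div}\sigma-d\operatorname{tr}\sigma)-\langle\operatorname{Ric}_\gamma,\sigma\rangle. \tag{2.4}$$

### 2.3. Infinitesimal Einstein deformations and the normalization equation

Put $E(g)=\operatorname{Ric}_g-\lambda g$. Let $\delta=-\operatorname{tr}\nabla$, let $\delta^*X=\frac12\mathcal L_Xg$, and let $\beta=\delta+\frac12d\operatorname{tr}$ be the Bianchi operator. Let $\mathring R$ be the action of curvature on symmetric 2-tensors, with the sign for which $\mathring Rg=\operatorname{Ric}$, and put $P=\nabla^*\nabla-2\mathring R$.

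For any metric,
$$\beta E(g)=0,\qquad 2\beta\delta^*=\nabla^*\nabla-\operatorname{Ric}. \tag{2.5}$$
At an Einstein metric [Be, 1.174 and Ch. 12],
$$2E'(h)=Ph-2\delta^*\beta h,\qquad \beta Ph=(\nabla^*\nabla-\lambda)\beta h,\qquad \operatorname{tr}Ph=(\Delta-2\lambda)\operatorname{tr}h. \tag{2.6}$$

An *infinitesimal Einstein deformation* is a smooth $h$ with $E'(h)=0$. Every Lie derivative $\mathcal L_Xg$ is one, whether or not $X$ is tangent to $\Sigma$.

For an arbitrary metric, the Gauss equation reads $S_\gamma=Q(g)+\operatorname{tr}E-2E(\nu,\nu)$. Hence every infinitesimal Einstein deformation satisfies
$$Q'(h)=S'(h^\top). \tag{2.7}$$

To normalize a deformation $h_0$ is to find $X$ with $\beta(h_0+\mathcal L_Xg)=0$, that is,
$$(\nabla^*\nabla-\lambda)X=-\beta h_0. \tag{2.8}$$
The choice of boundary conditions for this equation is made in Section 4.

## 3. Analysis on manifolds with boundary

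### 3.1. Some reminders on elliptic problems

We use three standard facts.

**(a) A criterion for index zero.** Let $\mathcal P$ be an operator with smooth coefficients and principal part $\nabla^*\nabla$ on a vector bundle over $M$. Let $\mathcal B_j$ be smooth boundary operators of orders $m_j\in\{0,1\}$, whose total rank is the rank of the bundle. Freeze the principal parts at a point of $\Sigma$, in orthonormal coordinates $(x,t)$ with $t$ pointing inward.

Suppose that, for every $(\zeta,z)\neq(0,0)$ with $\zeta\in T^*\Sigma$ and $z\ge0$, no nonzero section
$$e^{i\zeta\cdot x-pt}\,\hat h,\qquad p=\sqrt{|\zeta|^2+z},$$
satisfies the frozen boundary conditions. Then
$$(\mathcal P,\mathcal B):C^{k,\alpha}\longrightarrow C^{k-2,\alpha}\times\textstyle\prod_j C^{k-m_j,\alpha}(\Sigma)$$
is Fredholm of index zero, and its kernel is smooth. The case $z=0$ is the complementing condition of [ADN]. The cases $z>0$ make $(\mathcal P+z,\mathcal B)$ invertible for large $z$ [AV].

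**(b) Relative boundary conditions.** The Hodge Laplacian $\Delta_H$ on 1-forms, with the conditions $X^\top=0$ and $\delta X=0$ on $\Sigma$, is elliptic, self-adjoint and nonnegative. Its kernel consists of closed and coclosed forms [Sw].

**(c) Unique continuation.** If $Ph=0$, and $h$ and $\nabla h$ vanish on $\Sigma$, then $h=0$. This is Aronszajn's theorem [Ar], applied to the extension of $h$ by zero across $\Sigma$.

### 3.2. Stokes formulas

Let $\eta$ be a 1-form with values in a flat orthogonal bundle, with $\eta^\top=0$ on $\Sigma$. The Bochner–Reilly formula is
$$\int_M|d\eta|^2+|\delta\eta|^2=\int_M|\nabla\eta|^2+\lambda|\eta|^2+\int_\Sigma H|\eta(\nu)|^2 .$$

**Lemma 3.1.** *Assume $\lambda=0$ and $H>0$. If such a form $\eta$ is closed and coclosed, then $\eta=0$.*

*Proof.* The formula shows that $\eta$ is parallel and vanishes along $\Sigma$. ∎

The next statement is Koiso's formula, with its boundary term. In an orthonormal frame $(e_a)$ of $M$ diagonalizing $h$, with eigenvalues $h_a$, put
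$$\mathcal K(h)=-\sum_{a<b}K(e_a,e_b)\,(h_a+h_b)^2 .$$

**Proposition 3.2.** *If $g$ is Einstein, $Ph=0$ and $\delta h=0$, then*
$$\int_M|d^\nabla h|^2+\mathcal K(h)=\int_\Sigma\langle B,\sigma\rangle+\langle b,w\rangle .$$

*Proof.* Since $\delta h=0$, the Weitzenböck formula [Be, 12.69] reads
$$Ph=\delta^\nabla d^\nabla h-\lambda h-\mathring Rh.$$
With $K_{ab}=K(e_a,e_b)$, we have
$$\lambda|h|^2=\sum_{a\ne b}K_{ab}h_a^2,\qquad\langle\mathring Rh,h\rangle=\sum_{a\neq b}K_{ab}h_ah_b.$$
Thus $-\lambda|h|^2-\langle\mathring Rh,h\rangle=\mathcal K(h)$. Finally, Stokes' formula gives
$$\int_M\langle\delta^\nabla d^\nabla h,h\rangle=\int_M|d^\nabla h|^2-\int_\Sigma\sum_i\langle d^\nabla h(\nu,e_i),h(e_i,\cdot)\rangle,$$
and the last integrand is $\langle B,\sigma\rangle+\langle b,w\rangle$. ∎

## 4. Normalization by the Bianchi gauge

### 4.1. Keeping the boundary fixed

Since $\lambda\le0$, the operator $\nabla^*\nabla-\lambda$ is invertible under the condition $X|_\Sigma=0$. This gives the usual normalization, whose nonlinear form we now recall.

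Fix an integer $k\ge3$, a number $\alpha\in(0,1)$ and a smooth Einstein metric $g_0$. For another metric $g$, let $V_g$ be the 1-form $g$-dual to the tension field
$$g^{ab}\big(\Gamma(g_0)^c_{ab}-\Gamma(g)^c_{ab}\big)\,\partial_c$$
of the identity map $(M,g)\to(M,g_0)$. The derivative of $g\mapsto V_g$ at $g_0$ is $\beta$.

**Lemma 4.1.** *For $g$ close to $g_0$ in $C^{k,\alpha}$, there is a $C^{k+1,\alpha}$ diffeomorphism $\psi$ of $M$, fixing $\Sigma$ pointwise, with $V_{\psi_*g}=0$. Moreover $\psi_*g\to g_0$ in $C^{k,\alpha}$ as $g\to g_0$.*

*Proof.* Let $X\in C^{k+1,\alpha}$ be a small vector field vanishing on $\Sigma$. Then $\psi=\exp^{g_0}X$ is a diffeomorphism of $M$ fixing $\Sigma$.

The tension field of $\psi:(M,g)\to(M,g_0)$, pulled back by $d\psi$, lies in $C^{k-1,\alpha}$ and depends smoothly on $(X,g)$, because $g_0$ is smooth. Its derivative in $X$ at $(0,g_0)$ is the isomorphism $-(\nabla^*\nabla-\lambda)$. The implicit function theorem therefore gives $X=X(g)$, tending to $0$ as $g\to g_0$, for which $\psi$ is harmonic. This means that $V_{\psi_*g}=0$.

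The last assertion follows from $\psi_*g-g_0=\psi_*(g-g_0)+(\psi_*g_0-g_0)$. ∎

### 4.2. Letting the boundary move

The preceding gauge does not control the trace, so it is not suited to Koiso's formula. We free the normal component of $X$, and use this freedom to cancel the trace on $\Sigma$.

**Proposition 4.2.** *Let $g$ be Einstein, and assume $H>0$ if $\lambda=0$. Let $h_0$ be an infinitesimal Einstein deformation with $h_0^\top=0$. There is a smooth vector field $X$, of the form $f\nu$ along $\Sigma$, such that $h=h_0+\mathcal L_Xg$ satisfies*
$$Ph=0,\qquad\operatorname{tr}h=0,\qquad\delta h=0,\qquad h^\top=2fA. \tag{4.1}$$

*Proof.* On 1-forms, $\nabla^*\nabla-\lambda=\Delta_H-2\lambda$. With the boundary conditions of 3.1(b), this operator is injective. This is immediate if $\lambda<0$, and follows from Lemma 3.1 if $\lambda=0$. Being self-adjoint, it is invertible.

We can therefore solve (2.8) with
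$$X^\top=0,\qquad 2\,\delta X=\operatorname{tr}h_0\quad\text{on }\Sigma,$$
after first subtracting a smooth field which satisfies these two conditions.

Then $\beta h=0$ and $E'(h)=0$, so $Ph=0$ by (2.6). The function $\operatorname{tr}h=\operatorname{tr}h_0-2\delta X$ vanishes on $\Sigma$ and solves $(\Delta-2\lambda)\operatorname{tr}h=0$. It is therefore zero, and $\beta h=0$ reduces to $\delta h=0$. Finally, $(\mathcal L_Xg)^\top=2fA$ because $X=f\nu$ along $\Sigma$. ∎

## 5. Einstein deformations

### 5.1. Infinitesimal rigidity

The central computation is the following. It needs no hypothesis on the curvature or on the shape of $\Sigma$.

**Proposition 5.1.** *Let $g$ be Einstein, let $h$ and $f$ satisfy (4.1), and put $\xi=w-2\,df$. Then*
$$\int_M|d^\nabla h|^2+\mathcal K(h)+\int_\Sigma T(\xi,\xi)-4f^2\langle T,R_\nu\rangle=0. \tag{5.1}$$

*Proof.* We evaluate the two boundary terms of Proposition 3.2. Since $\sigma=2fA$, we have $\sigma-(\operatorname{tr}\sigma)\gamma=-2fT$. The Codazzi equation then gives
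$$\operatorname{div}\sigma-d\operatorname{tr}\sigma=-2\,T\,df. \tag{5.2}$$

*The mixed term.* From $\delta h=0$ and (2.3),
$$\nabla_\nu h_{i\nu}=-\sum_j\nabla_jh_{ji}=-(\operatorname{div}\sigma+Hw+Aw)_i .$$
From $h_{\nu\nu}=-\operatorname{tr}\sigma$ and (2.3),
$$\nabla_ih_{\nu\nu}=-(d\operatorname{tr}\sigma+2Aw)_i .$$
Subtracting and using (5.2), we obtain
$$b=-(\operatorname{div}\sigma-d\operatorname{tr}\sigma)-Tw=-T\xi. \tag{5.3}$$

*The tangential term.* The conditions $\operatorname{tr}h=0$ and $\delta h=0$ show that $\sum_i\nabla_\nu h_{ii}$ and $\sum_i\nabla_ih_{\nu i}$ both equal $-\nabla_\nu h_{\nu\nu}$. Thus $\operatorname{tr}B=0$, and
$$\langle B,\sigma\rangle=2f\langle A,B\rangle=-2f\langle T,B\rangle. \tag{5.4}$$

The contraction $\langle T,B\rangle$ is exactly the one controlled by the Gauss equation. Indeed $E'(h)=0$ by (2.6), so (2.7) holds. By Lemma 2.2, (2.4) and (5.2), it reads
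$$\langle T,B\rangle-\operatorname{div}(Tw)-2f\langle TA,A\rangle=-2\operatorname{div}(T\,df)-2f\langle\operatorname{Ric}_\gamma,A\rangle .$$
By (2.1) and $\lambda=\operatorname{tr}R_\nu$,
$$\langle TA-\operatorname{Ric}_\gamma,A\rangle=\langle R_\nu,A\rangle-\lambda H=-\langle T,R_\nu\rangle .$$
The terms cubic in $A$ have cancelled, and we are left with
$$\langle T,B\rangle=\operatorname{div}(T\xi)-2f\langle T,R_\nu\rangle. \tag{5.5}$$

Combining (5.3), (5.4) and (5.5), and integrating by parts on $\Sigma$, we find
$$\int_\Sigma\langle B,\sigma\rangle+\langle b,w\rangle=\int_\Sigma T(\xi,2\,df)+4f^2\langle T,R_\nu\rangle-T(\xi,w).$$
Since $2\,df-w=-\xi$, Proposition 3.2 gives (5.1). ∎

**Theorem 5.2.** *Let $g$ be a smooth Einstein metric on $M$, and let $h_0$ be an infinitesimal Einstein deformation with $h_0^\top=0$.*

1. *If $K\le0$ and $T>0$, then $h_0=\mathcal L_Yg$ for a vector field $Y$ vanishing on $\Sigma$.*
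2. *If $K<0$ and $T\ge0$, then $h_0=\mathcal L_Yg$ for a vector field $Y$ which is normal along $\Sigma$ and vanishes at every point of $\Sigma$ where $A\neq0$.*

*Proof.* Take $X$, $f$ and $h$ as in Proposition 4.2. We will show that $h=0$. Then $Y=-X$ has the required properties, because $2fA=h^\top=0$, and $A$ vanishes nowhere when $T>0$.

In both cases $\mathcal K(h)\ge0$, $T\geq0$ and $R_\nu\le0$. Hence each of the four terms of (5.1) vanishes identically.

*Case 2.* The equality $\mathcal K(h)=0$ gives $h_a+h_b=0$ for all $a\ne b$. As $n\ge3$, this forces $h=0$.

*Case 1, with $\lambda<0$.* We have $d^\nabla h=0$ and $\xi=0$. The form $R_\nu$ is nonpositive with negative trace, so $\langle T,R_\nu\rangle<0$ and $f=0$. It follows that $\sigma=0$, $w=0$ and $h_{\nu\nu}=-\operatorname{tr}\sigma=0$.

Thus $h$ vanishes on $\Sigma$, and so do its tangential derivatives. The equation $d^\nabla h=0$ gives $\nabla_\nu h_{ij}=\nabla_\nu h_{i\nu}=0$ on $\Sigma$, and $\operatorname{tr}h=0$ gives $\nabla_\nu h_{\nu\nu}=0$. By 3.1(c), $h=0$.

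*Case 1, with $\lambda=0$.* Now $g$ is flat, $d^\nabla h=0$ and $w=2\,df$. Along $\Sigma$,
$$h(e_i,\cdot)=2fAe_i+2(D_if)\,\nu=\nabla_i(2f\nu).$$
Let $Z$ be the 1-form with $\nabla^*\nabla Z=0$ and $Z|_\Sigma=2f\nu$. Then $h-\nabla Z$ is a closed and coclosed 1-form with values in the flat bundle $T^*M$, and its tangential part vanishes. By Lemma 3.1, $h=\nabla Z$.

Since $h$ is symmetric and trace-free, $Z$ is closed and coclosed. Also $Z^\top=0$. Lemma 3.1 gives $Z=0$, hence $h=0$. ∎

### 5.2. Construction of Einstein metrics with given boundary

Let $g_0$ be a smooth Einstein metric with $K\le0$ and $T>0$, and let $\gamma_0=g_0^\top$.

By (2.2), the boundary metric of a $C^{k,\alpha}$ Einstein metric has its scalar curvature in $C^{k-1,\alpha}$. This is one derivative more than expected, and it is Anderson's obstruction to ellipticity. The natural space of boundary data is therefore
$$\mathcal G=\{\gamma\text{ a }C^{k,\alpha}\text{ metric on }\Sigma\ :\ S_\gamma\in C^{k-1,\alpha}\},$$
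with the distance $\|\gamma-\gamma'\|_{k,\alpha}+\|S_\gamma-S_{\gamma'}\|_{k-1,\alpha}$. The $C^{k+1,\alpha}$ metrics embed continuously in $\mathcal G$.

We will prescribe only the conformal class of $g^\top$, and add a form of the Gauss equation as a further boundary condition. The use of the Gauss equation to recover a lost derivative goes back to Nirenberg [Ni]. For a metric $g$ on $M$, a metric $\gamma$ on $\Sigma$ and functions $\varphi,s$ on $\Sigma$, put
$$F(g,\varphi;\gamma,s)=\Big(E(g)+\delta_g^*V_g,\quad V_g|_\Sigma,\quad g^\top-e^{2\varphi}\gamma,\quad e^{2\varphi}Q(g)+\varphi-s\Big).$$
With $g,\varphi,\gamma$ in $C^{k,\alpha}$ and $s$ in $C^{k-1,\alpha}$, this is a smooth map into
$$C^{k-2,\alpha}(M)\times C^{k-1,\alpha}(\Sigma)\times C^{k,\alpha}(\Sigma)\times C^{k-1,\alpha}(\Sigma).$$
It vanishes at $(g_0,0;\gamma_0,S_{\gamma_0})$.

**Lemma 5.3.** *Let $g$ be close to $g_0$ and let $\gamma\in\mathcal G$. Then $F(g,\varphi;\gamma,S_\gamma)=0$ if and only if*
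$$\varphi=0,\qquad V_g=0,\qquad E(g)=0,\qquad g^\top=\gamma.$$

*Proof.* The "if" part follows from (2.2). Conversely, assume $F=0$ and apply $\beta_g$ to the first component. By (2.5),
$$(\nabla^*\nabla-\operatorname{Ric}_g)V_g=0,\qquad V_g|_\Sigma=0 .$$
Since $\operatorname{Ric}_g$ is close to $\lambda g\le0$, integration by parts and the Poincaré inequality give $V_g=0$. Hence $g$ is Einstein.

By (2.2), $Q(g)$ is now the scalar curvature of $g^\top=e^{2\varphi}\gamma$. So
$$e^{2\varphi}Q(g)=S_\gamma+2(n-2)\Delta_\gamma\varphi-(n-2)(n-3)|d\varphi|_\gamma^2 .$$
The last component of $F=0$ becomes
$$2(n-2)\Delta_\gamma\varphi-(n-2)(n-3)|d\varphi|_\gamma^2+\varphi=0 .$$
At a maximum of $\varphi$ this gives $\varphi\le0$, and at a minimum it gives $\varphi\ge0$. Thus $\varphi=0$ and $g^\top=\gamma$. ∎

By (2.6), the derivative of $F$ with respect to $(g,\varphi)$ at the base point is
$$L(h,\varphi)=\Big(\tfrac12Ph,\quad\beta h|_\Sigma,\quad h^\top-2\varphi\gamma_0,\quad Q'(h)+(2S_{\gamma_0}+1)\varphi\Big).$$

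**Proposition 5.4.** *The operator $L$ is an isomorphism.*

*Proof.* We show that $L$ has index zero and is injective.

*Index.* The trace of the third component determines $\varphi$ from $h^\top$. After eliminating $\varphi$, we have the operator $P$ with three boundary operators: $\beta h$, the trace-free part of $h^\top$, and $Q'(h)$ up to terms of order zero. Their total rank is $n(n+1)/2$. By Lemma 2.2, the principal part of $Q'(h)$ is
$$T^{ij}(\partial_\nu h_{ij}-2\,\partial_ih_{\nu j}).$$
Linear boundary conditions of this type were studied by Anderson [An, §3]. We verify criterion 3.1(a) directly.

Let $h=e^{i\zeta\cdot x-pt}\hat h$ satisfy the frozen conditions, with $\nu=-\partial_t$ and $p^2=|\zeta|^2+z>0$. Write
$$\hat h^\top=u\,\gamma_0,\qquad \hat h(\partial_t,\cdot)^\top=v,\qquad\hat h(\partial_t,\partial_t)=a,\qquad c=u-\tfrac12\big((n-1)u+a\big).$$
The tangential and normal parts of $\beta h=0$ are
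$$p\,v=ic\,\zeta,\qquad i\langle\zeta,v\rangle=\tfrac12\,p\,\big(a-(n-1)u\big)=-p\,\big(c+(n-2)u\big).$$
Eliminating $v$ gives
$$zc+(n-2)\,p^2u=0 .$$
The last boundary condition is $pu\operatorname{tr}T+2i\,T(\zeta,v)=0$, that is,
$$p^2u\operatorname{tr}T=2c\,T(\zeta,\zeta).$$
Together these give
$$c\,\big(z\operatorname{tr}T+2(n-2)\,T(\zeta,\zeta)\big)=0 .$$
Since $T>0$ and $(\zeta,z)\ne(0,0)$, we get $c=0$, and then $u=0$, $v=0$ and $a=0$. So $L$ is Fredholm of index zero, with smooth kernel.

*Injectivity.* Suppose $L(h,\varphi)=0$. By (2.6), $(\nabla^*\nabla-\lambda)\beta h=0$. As $\beta h$ vanishes on $\Sigma$, it vanishes on $M$. Hence $E'(h)=0$, and (2.7) and (2.4) give
$$Q'(h)=S'(2\varphi\gamma_0)=2(n-2)\Delta\varphi-2S_{\gamma_0}\varphi .$$
The last component of $L$ then reads $2(n-2)\Delta\varphi+\varphi=0$. So $\varphi=0$ and $h^\top=0$.

By Theorem 5.2, $h=\mathcal L_Yg_0$ with $Y|_\Sigma=0$. Finally, $\beta h=0$ means $(\nabla^*\nabla-\lambda)Y=0$. Thus $Y=0$ and $h=0$. ∎

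**Theorem 5.5.** *Let $g_0$ be a smooth Einstein metric on $M$ with $K\le0$ and $T>0$. Let $k\geq3$ and $0<\alpha<1$. There are a neighbourhood $\mathcal V$ of $\gamma_0$ in $\mathcal G$, a neighbourhood $\mathcal U$ of $g_0$ in $C^{k,\alpha}$, and a continuous map $\gamma\mapsto g(\gamma)$ from $\mathcal V$ to the $C^{k,\alpha}$ metrics on $M$, with $g(\gamma_0)=g_0$, such that:*

1. *the metric $g(\gamma)$ is Einstein and induces $\gamma$ on $\Sigma$;*
2. *every Einstein metric $g\in\mathcal U$ has $g^\top\in\mathcal V$ and equals $\psi^*g(g^\top)$, for a $C^{k+1,\alpha}$ diffeomorphism $\psi$ fixing $\Sigma$ pointwise.*

*Proof.* By Proposition 5.4 and the implicit function theorem, for $(\gamma,s)$ close to $(\gamma_0,S_{\gamma_0})$ the equation $F=0$ has a unique solution $(g,\varphi)$ close to $(g_0,0)$. This solution depends smoothly on $(\gamma,s)$. Taking $s=S_\gamma$ defines $g(\gamma)$, and Lemma 5.3 gives the first assertion.

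Now let $g$ be Einstein and close to $g_0$, and put $\gamma=g^\top$. Since $S_\gamma=Q(g)$, the metric $\gamma$ is close to $\gamma_0$ in $\mathcal G$. Take $\psi$ as in Lemma 4.1. The metric $\psi_*g$ is Einstein, is close to $g_0$, induces $\gamma$, and satisfies $V_{\psi_*g}=0$. By Lemma 5.3,
$$F(\psi_*g,0;\gamma,S_\gamma)=0.$$
The uniqueness in the implicit function theorem gives $\psi_*g=g(\gamma)$. ∎

No derivative is lost in this statement: near $g_0$, the boundary values of $C^{k,\alpha}$ Einstein metrics fill a whole neighbourhood in $\mathcal G$. Note also that the curvature hypothesis entered this subsection only through Theorem 5.2. The conclusion therefore holds at any Einstein metric with $\lambda\le0$ and $T>0$ which is infinitesimally rigid in the sense of Theorem 5.2(1).

## 6. Behaviour of the solutions

### 6.1. Regularity

**Proposition 6.1.** *If $\mathcal V$ is small enough and $\gamma\in\mathcal V$ is smooth, then $g(\gamma)$ is smooth up to the boundary.*

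*Proof.* The complementing condition is open. So for small $\mathcal V$, the linearization of $F$ at $(g(\gamma),0)$ is still elliptic.

Take tangential difference quotients of the equation $F=0$ in boundary charts. They solve uniformly elliptic linear problems, whose coefficients and right-hand sides are bounded in the Hölder spaces of Section 5.2. The Schauder estimates of [ADN] put the tangential derivatives of $g(\gamma)$ in $C^{k,\alpha}$. The interior equation expresses the second normal derivative in terms of the other derivatives of order at most two. Together with interior regularity, this gives $g(\gamma)\in C^{k+1,\alpha}$, and we iterate. ∎

The conditions $K<0$ and $A>0$ are open. We thus obtain, in every dimension, the openness step of the continuity method for the Weyl problem.

**Corollary 6.2.** *The set of smooth metrics on $\Sigma$ induced by negatively curved Einstein metrics on $M$ with strictly convex boundary is open in the $C^\infty$ topology.*

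**Corollary 6.3.** *Let $M$ be a smooth compact domain with connected boundary, either in $\mathbb R^n$ with $S_\gamma>0$, or in $\mathbb H^n$ with $S_\gamma>-(n-1)(n-2)$. Every smooth metric close to $\gamma$ is induced by a smooth Einstein metric on $M$, with $\lambda=0$ or $\lambda=-(n-1)$ respectively. It is locally unique in the sense of Theorem 5.5.*

*Proof.* By (2.2), $H$ never vanishes. It is positive at a point of $\Sigma$ farthest from a given point, hence everywhere. Apply Lemma 2.1, Theorem 5.5 and Proposition 6.1. ∎

### 6.2. Symmetries

The extension of boundary isometries was studied in [An], under assumptions on the fundamental group and on the invariance of the mean curvature. In our setting neither is needed.

**Corollary 6.4.** *If $g$ is Einstein with $K\le0$ and $T>0$, every Killing field of $(\Sigma,\gamma)$ extends to a Killing field of $(M,g)$.*

*Proof.* Extend the given field to any smooth vector field $Z$ on $M$. Then $h_0=\mathcal L_Zg$ is an infinitesimal Einstein deformation with $h_0^\top=0$. By Theorem 5.2, $h_0=\mathcal L_Yg$ with $Y|_\Sigma=0$. The field $Z-Y$ is the required extension. ∎

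### 6.3. The hypotheses

Some assumption on the curvature is necessary for rigidity. Following York [Yo], consider the region $r\le\rho$ of the four-dimensional Riemannian Schwarzschild metric of mass $m$. Its boundary is a strictly convex product $S^1\times S^2$. The sphere has radius $\rho$, and the circle has length
$$8\pi m\sqrt{1-2m/\rho}.$$
For fixed $\rho$, this length is stationary at $m=\rho/3$. Varying $m$ there gives an infinitesimal Einstein deformation with $h^\top=0$. It is not trivial, since it changes the maximum of the norm of the curvature tensor to first order.

For existence, $T>0$ cannot be weakened to $T\ge0$, even at the linear level. At a point where $A=0$, Lemma 2.2 gives $Q'(h)=0$. By (2.7), every infinitesimal Einstein deformation then satisfies $S'(h^\top)=0$ at that point, so $h^\top$ cannot be prescribed freely.

&nbsp;

We end with what is not proved here. A global solution of the Weyl problem would require a priori estimates along a path of boundary metrics, and nothing above prevents the sectional curvature from changing sign along such a path. The case $\lambda>0$ is also untouched, since (5.1) then has terms of both signs. Finally, the boundary terms of (5.1) involve no derivative of $A$. This suggests looking for a version of the identity on nonsmooth convex boundaries, which in dimension three is the setting of [DS].
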